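# The parity conjecture for semistable abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that the parity conjecture for semistable principally polarized abelian varieties over number fields, of any dimension, follows from the finiteness of their Tate–Shafarevich groups. Unconditionally, we prove the 2-parity conjecture for every abelian variety that is semistable above 2 and whose 2-torsion field has degree a power of 2.

The proof uses a sign-valued field theory in which local Galois groups play the role of surfaces. Its action is a cup product evaluated in a two-step cochain model, similar to the one in Monnier's construction of Wu Chern–Simons theory. We show that the local groups of a number field together bound a free pro-2 group, and deduce a product formula for the parity of the Selmer rank. The local factors turn out to be the local root numbers.

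## 1 Introduction and summary

Let $A$ be an abelian variety of dimension $g$ over a number field $K$. The conjecture of Birch and Swinnerton-Dyer predicts that
$$(-1)^{\operatorname{rk}A(K)}=W(A/K):=\prod_v W(A/K_v),\tag{1.1}$$
where the $W(A/K_v)$ are the local root numbers. This is the *parity conjecture*. Replacing the rank by the corank $\operatorname{rk}_p(A/K)$ of the $p^\infty$-Selmer group gives the *$p$-parity conjecture*. The two agree when the $p$-primary part of the Tate–Shafarevich group $\mathrm{Sha}(A/K)$ is finite.

In Theorem 6.6 we prove the 2-parity conjecture when $\mathrm{Gal}(K(A[2])/K)$ is a 2-group and $A$ is semistable above 2. There is no condition on the dimension, the polarization or the reduction at odd places. In Theorem 6.7 we deduce (1.1) for all semistable principally polarized $A$ such that $\mathrm{Sha}(A/K(A[2]))$ is finite.

**Relation to existing literature.** For elliptic curves, T. and V. Dokchitser derived (1.1) from the finiteness of $\mathrm{Sha}$ [DD2]. The closest earlier work is that of V. Dokchitser and Maistret [DM]. They did the same for semistable principally polarized surfaces, assuming good ordinary reduction above 2 in the case of Jacobians. We remove both this assumption and the restriction on the dimension.

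In arbitrary dimension, the $p$-parity conjecture is known under local hypotheses for odd $p$ in the presence of a suitable isogeny [CFKS], and for hyperelliptic Jacobians over quadratic extensions when $p=2$ [Mor]. The paper [DGKM] expresses the parity of the rank of a Jacobian by local terms, assuming finiteness of $\mathrm{Sha}$, without identifying their product with the root number in general. To our knowledge, our two theorems are new for every $g\ge2$.

In [DD2, DM], the local terms differ from the root numbers by Hilbert symbols, which have to be found from explicit equations. Our local terms have no such error.

**Sign from a cochain model.** The method resembles Monnier's construction of Chern–Simons theory at half-integer level [Mon]. There, an action that is ambiguous by a sign in ordinary cohomology is defined in a cochain model consisting of pairs: a cocycle with local coefficients, and a cochain trivializing a square of it. Steenrod's product $\cup_1$ controls the failure of symmetry, and a Wu class supplies a linear correction. A bounding manifold determines a Lagrangian on its boundary, and determinants are used to compare different Lagrangians.

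We work with one-relator pro-2 groups, without using any theorem of [Mon]. Our cochain model extends the cup product to a nondegenerate form on the cocycles of a free group. The determinant of this form has an explicit square root, which assigns a sign to each Lagrangian. The Wu class of a local field is the class of $-1$. Its contribution to the sign is the factor $\det M(-1)$ familiar from root numbers.

**Fillings.** A Selmer group is the intersection of a global and a local Lagrangian [PoR], and its parity is constant in suitable families [Ne]. Global Galois representations admit too few deformations for this to suffice. We show that the global Lagrangian can be replaced by one coming from a free pro-2 group, the analogue of a handlebody. The representations of this group can be deformed to a sum of characters.

The analogy between number fields and Chern–Simons theory is due to M. Kim [KimM]. Related statements about symplectic local systems on 3-manifolds appear in [AV, SW]. For surface groups, the Fox calculus of Section 3 goes back to [Tu, Go].

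**Limitations.** We do not treat additive reduction above 2. Theorem 6.7 is conditional on the finiteness of $\mathrm{Sha}$, as are its predecessors.

**Organization of the paper.** Section 2 introduces relators and symplectic representations. Section 3 defines the action and computes its determinant. Section 4 constructs the sign and proves its gluing and boundary formulas. Section 5 proves the product formula for number fields. Section 6 computes the local signs and proves the main theorems, and Section 7 gives examples. Two appendices contain the deformation arguments.

## 2 Background structures

All representations, homomorphisms and cochains are continuous.

### 2.1 Relators

Let $\Phi$ be the free pro-2 group on $z_1,\dots,z_n$, let $\Lambda=\mathbb Z_2[[\Phi]]$, and fix a character $\chi:\Phi\to\mathbb Z_2^\times$. The Fox derivatives $\partial_i:\Phi\to\Lambda$ are the 1-cocycles with $\partial_iz_j=\delta_{ij}$. Every 1-cocycle $a$ satisfies $a(\gamma)=\sum_i\partial_i\gamma\cdot a(z_i)$.

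The formula $\gamma^*=\chi(\gamma)\gamma^{-1}$ defines an anti-involution of $\Lambda$. It takes the augmentation ideal to $I_\chi:=\ker(\chi:\Lambda\to\mathbb Z_2)$. Hence $I_\chi$ is a free right module on the elements
$$z_i^*-1=-(z_i-\chi(z_i))z_i^{-1}.$$

**Definition 2.1.** An element $r\in\Phi$ is a *standard relator* if the basis is divided into consecutive blocks and $r$ is the ordered product of one word per block, each of one of the following types.

- **I.** The block is $\{x\}$, the word is $x^2$, and $\chi(x)=-1$.
- **II.** The block is $\{x,y\}$, the word is $yxy^{-1}x^{-m}$ with $m\in\mathbb Z_2^\times$, and $\chi(x)=1$, $\chi(y)=m$.

The derivative of a word of type I is $1+x$. For type II, put $P=(1-x^{-m})/(x-1)\in\mathbb Z_2[[x-1]]$. The derivatives of the word are
$$\partial_y=1-yxy^{-1},\qquad \partial_x=(y-P)+\partial_y\cdot P.\tag{2.1}$$
All these derivatives lie in $I_\chi$. We will use repeatedly the following consequence: *a 1-cocycle with values in a module on which $\Phi$ acts through $\chi$ vanishes at $r$.*

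The *Wu element* $\omega\in\Phi$ is the product over the blocks of $x$ (type I) or $x^{(1-m)/2}$ (type II). It satisfies $\omega^2=r$ in $\Phi^{\rm ab}$ and $\chi(\omega)=(-1)^n$. To a block $b$ of type II we also attach the unit
$$\nu_b=x^{(1-m)/2}\,\frac{x^m-1}{x-1}\in\Lambda^\times,\qquad \nu_b^*=\nu_b.$$

### 2.2 Symplectic representations

Let $E$ be a finite extension of $\mathbb Q_2$, which we enlarge when needed. We write $\mathcal O$, $\varpi$, $k$ for its ring of integers, a uniformizer and its residue field. For a representation $U$ of $\Phi$, put $Z(U)=Z^1(\Phi,U)\simeq U^n$.

A *symplectic representation* is a representation $V$ over $E$, of dimension $2g$, with a nondegenerate alternating form satisfying $B(\gamma v,\gamma v')=\chi(\gamma)B(v,v')$. The form $B^g/g!$ gives $V$, and hence $Z(V)$, a volume form.

Each $\nu_b$ acts on $V$ as a self-adjoint operator. Its Pfaffian is defined by $B(\nu_b\cdot,\cdot)^g=\mathrm{Pf}_V(\nu_b)B^g$, and its square is $\det_V\nu_b$. Put
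$$\sigma(V)=\prod_b\mathrm{Pf}_V(\nu_b).$$
If $M\subset V$ is an isotropic subrepresentation, expanding the Pfaffians in an adapted basis gives
$$\sigma(V)=\sigma(M^\perp/M)\prod_b{\det}_{V/M^\perp}(\nu_b).\tag{2.2}$$

Our reference representation is the hyperbolic sum $V_g^\circ=E^g\oplus E(\chi)^g$.

## 3 Action

We fix a standard relator $r$.

### 3.1 Cochain model

Let $a,b$ be 1-cocycles with values in two modules. Suppose these modules have an equivariant pairing $(\cdot,\cdot)$ into a module on which $\Phi$ acts through $\chi$. Since $\Phi$ is free, $a\cup b$ has a trivialization $h$:
$$h(\gamma\gamma')=h(\gamma)+\chi(\gamma)h(\gamma')+(a(\gamma),\gamma b(\gamma')).\tag{3.1}$$
Two solutions differ by a 1-cocycle, which vanishes at $r$. So the *action*
$$\langle a,b\rangle:=h(r)$$
is well defined. It is not required that $r$ act trivially on the modules, or that $a$ and $b$ vanish at $r$.

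Take in particular $a=\partial_i$, $b=\partial_j$ and the pairing $(\lambda,\mu)=\lambda^*\mu$ on $\Lambda$. Let $h_{ij}$ solve (3.1), and put $\Theta_{ij}=h_{ij}(r)\in\Lambda$. For general $a,b$, the function $\gamma\mapsto\sum_{i,j}(a(z_i),h_{ij}(\gamma)b(z_j))$ solves (3.1). Therefore
$$\langle a,b\rangle=\sum_{i,j}(a(z_i),\Theta_{ij}b(z_j)).\tag{3.2}$$

**Proposition 3.1.** *Let $V$ be symplectic, $a,b\in Z(V)$ and $v\in V$. Write $\delta v(\gamma)=\gamma v-v$. Then*
$$\langle a,b\rangle-\langle b,a\rangle=B(a(r),b(r)),\qquad \langle\delta v,b\rangle=-B(v,b(r)).\tag{3.3}$$
*Moreover $\sum_i(z_i^*-1)\Theta_{ij}=-\partial_jr$.*

*Proof.* The Steenrod product $c(\gamma)=B(a(\gamma),b(\gamma))$ satisfies
$$c(\gamma\gamma')=c(\gamma)+\chi(\gamma)c(\gamma')+B(a(\gamma),\gamma b(\gamma'))-B(b(\gamma),\gamma a(\gamma')).$$
This is the difference of the equations (3.1) for $(a,b)$ and $(b,a)$, which proves the first identity. For any pairing, $h(\gamma)=-(v,b(\gamma))$ solves (3.1) when $a=\delta v$. This proves the second. The third is the same computation in $\Lambda$, with $v=1$ and $b=\partial_j$. ∎

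### 3.2 Determinant

**Proposition 3.2.** *The matrix $\Theta$ is invertible, and the $\partial_jr$ generate $I_\chi$ as a right ideal. For any representation $U$ of $\Phi$,*
$$\det(\Theta\,|\,U^n)={\det}_U(\omega)\prod_b{\det}_U(\nu_b).\tag{3.4}$$

*Proof.* By (3.1), $\Theta$ is block triangular, and its diagonal blocks are the matrices of the individual words. It is enough to compute these. By Proposition 3.1, $\Theta_{ij}=z_iC_{ij}$, where $C$ is determined by
$$\partial_jr=\sum_i(z_i-\chi(z_i))C_{ij}.$$

For type I, $C=1$ and $\Theta=x$.

For type II, put $Q=(m-P)/(x-1)$. Then
$$y-P=(x-1)Q+(y-m),\qquad \partial_y=-\big[(x-1)m+(y-m)(x-1)\big]y^{-1}.$$
With rows and columns ordered $x,y$, formula (2.1) gives
$$\Theta=\begin{pmatrix}x&0\\0&y\end{pmatrix}\begin{pmatrix}Q&m\\1&x-1\end{pmatrix}\begin{pmatrix}1&0\\0&-y^{-1}\end{pmatrix}\begin{pmatrix}1&0\\P&1\end{pmatrix}.\tag{3.5}$$
The second factor has commuting entries, and its determinant is the unit $-P$. So $\Theta$ is invertible, with determinant $\det_U(xP)$ on $U^2$. Since $xP=x^{(1-m)/2}\nu_b$, this is (3.4).

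The assertion about $I_\chi$ follows from the invertibility of $\Theta$ and Proposition 3.1. ∎

In particular, the Gram determinant of the action on $Z(V)$, in a basis of volume one, is
$$\chi(\omega)^g\sigma(V)^2=(-1)^{gn}\sigma(V)^2\ne0.\tag{3.6}$$

## 4 Sign

### 4.1 Polarizations

**Definition 4.1.** A *polarization* of $V$ is a subspace $L\subset Z(V)$ of dimension $gn$ with $\langle L,L\rangle=0$. It is *closed* if $a(r)=0$ for all $a\in L$.

Complete a basis $e$ of $L$ to a basis $(e,f)$ of $Z(V)$, and put
$$s(L)=\frac{\det\langle e_i,f_j\rangle}{\operatorname{vol}(e,f)}.\tag{4.1}$$
This is independent of the bases, and it is nonzero by (3.6).

**Proposition 4.2.** *Let $L$ be a closed polarization and $L'$ any polarization. Then*
$$s(L)^2=\sigma(V)^2,\qquad s(L)=(-1)^{\dim L/(L\cap L')}s(L').$$

*Proof.* By (3.3), $\langle a,b\rangle=\langle b,a\rangle$ whenever $a\in L$. So the Gram determinant in a basis $(e,f)$ of volume one is $(-1)^{gn}s(L)^2$. Comparison with (3.6) gives the first formula.

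Choose a basis $I$ of $L\cap L'$. Extend it to bases $(I,X)$ of $L$ and $(I,Y)$ of $L'$, and then to a basis $(I,X,J,Y)$ of $Z(V)$. The numerators of (4.1) for $L$ and $L'$ are
$$\det\langle I,J\rangle\det\langle X,Y\rangle\quad\text{and}\quad\det\langle I,J\rangle\det\langle Y,X\rangle.$$
They are equal. The denominators differ by the exchange of $X$ and $Y$. ∎

### 4.2 Definition and reduction

Let $M\subset V$ be an isotropic subrepresentation of dimension $l$, and put $V'=M^\perp/M$. Let $L'$ be a polarization of $V'$. Its preimage $\tilde L'\subset Z(M^\perp)$ is a polarization of $V$.

Compute $s(\tilde L')$ in a basis adapted to $Z(M)\subset\tilde L'\subset Z(M^\perp)$. Since $\langle Z(M),Z(M^\perp)\rangle=0$, the matrix in (4.1) is block triangular, and
$$s(\tilde L')=\pm\det(\Theta\,|\,(V/M^\perp)^n)\,s(L').$$
We have $\det_{V/M^\perp}(\omega)=\chi(\omega)^l\det_M(\omega)^{-1}$. Together with (2.2) and (3.4), this gives
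$$\frac{\sigma(V)}{s(\tilde L')}=\pm{\det}_M(\omega)\,\frac{\sigma(V')}{s(L')},\tag{4.2}$$
with a sign depending only on $g$, $l$ and $n$. For $V'=0$, the last fraction is 1. In particular $c_g:=\sigma(V_g^\circ)/s(Z(E^g))$ is a sign. We define
$$\varepsilon(V,L)=c_g\,\sigma(V)/s(L).$$
For closed $L$, this is $\pm1$ by Proposition 4.2.

**Proposition 4.3.** *We have $\varepsilon(V,\tilde L')=\det_M(\omega)\,\varepsilon(V',L')$. In particular, $\varepsilon(V,Z(N))=\det_N(\omega)$ for a Lagrangian subrepresentation $N$.*

*Proof.* By (4.2), the formula holds up to a sign depending only on $g,l,n$. For $V=V_g^\circ$, $M=E^l$ and $L'=Z(E^{g-l})$, both sides equal 1. ∎

### 4.3 Gluing

Suppose that $\Phi$ is the free pro-2 product of finitely many groups $\Phi_v$ with standard relators $r_v$. Their ordered product $r$ is a standard relator.

**Proposition 4.4.** *If $L_v$ is a closed polarization of $V|_{\Phi_v}$ for each $v$, then $L=\bigoplus L_v$ is a closed polarization of $V$, and $\varepsilon(V,L)=\prod_v\varepsilon(V,L_v)$.*

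*Proof.* An element $a\in L$ vanishes on every product of the $r_v$. So (3.1) gives $\langle a,b\rangle=\sum_v\langle a,b\rangle_v$ for all $b\in Z(V)$. Hence $L$ is a closed polarization and $s(L)=\pm\prod s(L_v)$, where the sign comes from reordering a basis.

The formula therefore holds up to a sign depending only on $g$ and the ranks of the $\Phi_v$. Now take $V=V_g^\circ$ with the closed polarizations $Z(E(\chi)^g)$. Both sides equal $\chi(\omega)^g$, so the sign is $+1$. ∎

### 4.4 Sign on boundaries

Suppose $n=2d$. A *filling* is a surjection $f:\Phi\to F$ onto a free pro-2 group of rank $d$, such that $f(r)=1$ and $\chi$ factors through $F$.

**Proposition 4.5.** *For every symplectic representation $V$ of $F$, the subspace $L_F=f^*Z^1(F,V)$ is a closed polarization, and*
$$\varepsilon(V,L_F)=(-1)^{gd}.$$

*Proof.* The dimension of $L_F$ is $2gd=gn$, and its elements vanish at $r$. For $a,b\in L_F$ we can solve (3.1) on $F$, so $\langle a,b\rangle=h(1)=0$.

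Choose $d$ of the $z_i$ whose images $x_1,\dots,x_d$ form a basis of $F$. Let $\mathcal R$ be the completed local ring of $\mathrm{Sp}_{2g}^d$ over $\mathcal O$ at the identity of the special fibre. It is a power series ring over $\mathcal O$, with universal matrices $k_1,\dots,k_d$. The assignment
$$x_i\mapsto k_i\cdot\operatorname{diag}(1_g,\chi(x_i)1_g)$$
takes values in a pro-2 group, so it defines a representation of $F$ over $\mathcal R$. Its specialization at $k_i=1$ is $V_g^\circ$. By Lemma A.1, after enlarging $E$, the representation $V$ is also a specialization at an $\mathcal O$-point.

The function $\sigma$ is given by an element of $\mathcal R$. So is $s(L_F)$. To see this, take the basis of $L_F$ given by coordinate vectors on the chosen generators, and complete it by coordinate vectors on the remaining generators. This basis has entries in $\mathcal R$ and constant volume $\pm1$.

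By Proposition 4.2, $\sigma^2=s(L_F)^2$ at every $\mathcal O$-point, hence in $\mathcal R$. Since $\mathcal R$ is a domain, $\varepsilon(V,L_F)$ is the same at all these points.

For $V_g^\circ$, the intersection $L_F\cap Z(E^g)$ has codimension $gd$ in $L_F$. Propositions 4.2 and 4.3 give the value $(-1)^{gd}$. ∎

## 5 Number fields

From now on $\chi$ is the 2-adic cyclotomic character. We fix a generator of $\mathbb Z_2(1)$, identifying $\mu_{2^j}$ with $\mathbb Z/2^j(\chi)$. We regard the local invariants $\operatorname{inv}_v$ of classes with these coefficients as elements of $\mathbb Z/2^j$. Transgression is denoted by $\operatorname{tg}$.

### 5.1 Local fields

Let $G_v$ be the maximal pro-2 quotient of the absolute Galois group of $K_v$. Its minimal number of generators is
$$n_v=0,\quad1,\quad2,\quad[K_v:\mathbb Q_2]+2$$
for $v$ complex, real, finite of odd residue characteristic, and above 2, respectively. We call finite places of odd residue characteristic *odd*. For $v$ not complex, $G_v$ is a Demushkin group, so it has one relation. Its cohomology with 2-primary coefficients is that of $K_v$ [NSW, §7.5].

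We use the classification of Demushkin relations by Demushkin, Serre and Labute [Lab, Theorem 3]. It implies that any such relation, in a suitable basis of the free group, is a product of words $x^2$ and $x^cx^{-1}y^{-1}xy$, with $c\in2\mathbb Z_2$, in disjoint blocks exhausting the basis.

**Proposition 5.1.** *There is a presentation $G_v=\Phi_v/R_v$, with $\Phi_v$ free of rank $n_v$ and $R_v$ normally generated by a standard relator $r_v$, such that:*

1. *$\theta(r_v)=\operatorname{inv}_v(\operatorname{tg}\theta)$ for every $\Phi_v$-equivariant homomorphism $\theta:R_v\to\mathbb Z/2^j(\chi)$.*
2. *The Wu element corresponds to $-1\in K_v^\times$ under local reciprocity.*
3. *If $v$ is odd with residue field $\mathbb F_q$, then $r_v=yxy^{-1}x^{-q}$, where $x$ generates inertia and $y$ lifts Frobenius.*

*Proof.* For complex $v$, everything is trivial. Otherwise, start with a minimal presentation with relation $r$.

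By Kummer theory, $Z^1(G_v,\mathbb Z_2(\chi))$ surjects onto $H^1(G_v,\mathbb F_2)=\mathbb F_2^{n_v}$. By Nakayama's lemma, it is therefore all of $Z^1(\Phi_v,\mathbb Z_2(\chi))$. Thus $\chi(\partial_ir)=0$ for all $i$. It follows that transgression identifies the group of homomorphisms $\theta$ with $H^2(G_v,\mathbb Z/2^j(\chi))$.

Evaluation at $r$ is injective on this group. For real $v$, the group has order two, so (1) holds with $r_v=x^2$. For finite $v$, the group is $\mathbb Z/2^j$. Evaluation at $r$ is then $u\operatorname{inv}_v\circ\operatorname{tg}$, for a unit $u\in\mathbb Z_2^\times$ independent of $j$.

For $v\mid2$, put $r_v=r^{1/u}$ and apply the classification. With $m=1-c$ and $y'=x^{-m}y^{-1}$, we have
$$x^cx^{-1}y^{-1}xy=y'xy'^{-1}x^{-m}.$$
The equations $\chi(\partial_ir_v)=0$ force the values of $\chi$ required in Definition 2.1.

For odd $v$, start with the tame presentation in (3). Let $a$ be the unramified homomorphism to $\mathbb Z_2$ with $a(y)=1$, and let $b$ be a Kummer cocycle of a uniformizer. Then $\operatorname{inv}_v(a\cup b)=\pm1$. A solution $h$ of (3.1) restricts to a homomorphism on $R_v$ that transgresses to $\pm a\cup b$. By (3.2) and (3.5), $h(r)=q\,b(x)$. Since $b$ maps inertia isomorphically onto $\mathbb Z_2$, we can choose the generator $x$ so that $u=1$.

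Finally, the torsion subgroup of $G_v^{\rm ab}=\Phi_v^{\rm ab}/\langle\omega^2\rangle$ is cyclic and contains the nontrivial class of $-1$. Its unique element of order two is the class of $\omega$. This proves (2). ∎

Assertion (2) explains the name of $\omega$. The identity $a\cup a=a\cup(-1)$ on $H^1(K_v,\mathbb F_2)$ says that $(-1)$ is the first Wu class of $K_v$. We now write $\det M(-1)$ for $\det_M(\omega)$, and $h^i$ for the dimension of $H^i$.

Let $V$ be a symplectic representation of $G_v$. Let $\mathcal L\subset H^1(K_v,V)$ be Lagrangian for the Tate pairing, and let $L\subset Z^1(G_v,V)\subset Z(V)$ be its preimage.

This $L$ is a closed polarization. Indeed, for $a,b\in L$ we can solve (3.1) on $G_v$, so $\langle a,b\rangle=0$. For finite $v$, local duality and the Euler characteristic formula give $h^1(V)=2h^0(V)+2g(n_v-2)$, so $\dim L=gn_v$. For real $v$, both eigenspaces of complex conjugation are Lagrangian, and $L=Z(V^-)$ has dimension $g$. For complex $v$, $L=0$.

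We define the *local sign*
$$e_v(V,\mathcal L)=(-1)^{g(n_v-1)}\varepsilon(V,L).$$

### 5.2 Existence of a filling

Let $S$ be a finite set of places containing those above 2 and $\infty$, and suppose that the $S$-class group of $K$ is trivial. Let $G$ be the Galois group of the maximal pro-2 extension of $K$ unramified outside $S$.

Put $d=|S|$, so that $\sum_{v\in S}n_v=2d$. Let $\Phi$ be the free pro-2 product of the $\Phi_v$ for $v\in S$, and let $r=\prod r_v$. A choice of decomposition groups gives a map $\Phi\to G$.

We use three standard facts [NSW, Chapter VIII].

- $H^1(G,\mathbb F_2)$ is the group of $S$-units modulo squares, so it has dimension $d$.
- For $i=1,2$, the map $H^i(G,\mathbb F_2)\to\bigoplus_{v\in S}H^i(K_v,\mathbb F_2)$ is injective. For $i=1$ this follows from the triviality of the $S$-class group. For $i=2$ it follows by Poitou–Tate duality.
- The local invariants of a class in $H^2(G,\mathbb Z/2^j(\chi))$ sum to zero over $S$.

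In particular, $\Phi\to G$ is surjective. Write $G=F/R$ with $F$ free of rank $d$. Then $R$ lies in the Frattini subgroup of $F$, so every lift $f:\Phi\to F$ of $\Phi\to G$ is surjective.

**Proposition 5.2.** *For every lift $f$, the elements $f(r_v)$ normally generate $R$. There is a lift that is a filling.*

*Proof.* Let $\theta:R\to\mathbb Z/2^j(\chi)$ be $F$-equivariant. By Proposition 5.1 and the naturality of transgression,
$$\theta(f(r_v))=\operatorname{inv}_v(\operatorname{tg}\theta),\qquad\text{so}\qquad\theta(f(r))=0.\tag{5.1}$$
Suppose $j=1$ and $\theta$ kills every $f(r_v)$. Then $\operatorname{tg}\theta$ is locally trivial, hence zero. Since the presentation is minimal, $\theta=0$. This proves the first assertion.

For the second, let $R'$ be an open subgroup of $R$ that is normal in $F$. We show that some lift satisfies $f(r)\in R'$. The space of lifts is compact and the subgroups $R'$ have trivial intersection, so this suffices.

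We use induction on the order of $\bar R=R/R'$. Let $C$ be maximal among the abelian subgroups of $\bar R$ that are normal in $\bar F=F/R'$. Then $C$ is its own centralizer in $\bar R$. Otherwise the image of that centralizer in the pro-2 group $\bar F/C$ would contain a nontrivial central element, and adjoining a lift of it to $C$ would contradict maximality.

Conjugation makes $C$ a $\mathbb Z_2[[F]]$-module. Put $C'=I_\chi C$, where $I_\chi$ now denotes the kernel of $\chi$ on $\mathbb Z_2[[F]]$. This is a normal subgroup of $\bar F$.

Suppose $C'=0$. Then $F$ acts on $C$ through $\chi$, so $\bar R$ centralizes $C$, and $\bar R=C$. Thus $\bar R$ is a sum of modules $\mathbb Z/2^j(\chi)$. By (5.1), every lift satisfies $f(r)\in R'$.

Suppose $C'\ne0$. By induction, there is a lift for which the image of $f(r)$ in $\bar F$ lies in $C'$. Multiply each $f(z_i)$ on the left by a lift to $R$ of an element $c_i\in C$. In $\bar F$, this multiplies $f$ by the $C$-valued cocycle with values $c_i$. So it multiplies $f(r)$ by $\sum_i\partial_ir\cdot c_i$. By Proposition 3.2 and the surjectivity of $f$, these sums exhaust $C'$. We can therefore arrange that $f(r)\in R'$. ∎

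### 5.3 Product formula

Let $V$ be a symplectic representation of $G$, with Lagrangians $\mathcal L_v\subset H^1(K_v,V)$ for $v\in S$. Let $\operatorname{Sel}\subset H^1(G,V)$ be the space of classes whose localizations lie in the $\mathcal L_v$.

**Theorem 5.3.**
$$(-1)^{\dim\operatorname{Sel}-\dim V^G}=\prod_{v\in S}e_v(V,\mathcal L_v).$$

*Proof.* Choose a filling as in Proposition 5.2, and put $L=\bigoplus L_v$. An element of $L_F\cap L$ is a cocycle on $F$ that vanishes at each $f(r_v)$. Its restriction to $R$ is an equivariant homomorphism, so it vanishes on $R$.

Thus $L_F\cap L$ is the space of cocycles on $G$ representing Selmer classes. Its dimension is $\dim\operatorname{Sel}+2g-\dim V^G$. Since $\dim L=2gd$, Propositions 4.4, 4.2 and 4.5 give
$$\prod_v\varepsilon(V,L_v)=\varepsilon(V,L)=(-1)^{\dim\operatorname{Sel}-\dim V^G}(-1)^{gd}.$$
The theorem follows because $\sum_{v\in S}(n_v-1)=d$. ∎

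## 6 Root numbers

In Sections 6.1–6.3, $V$ is a symplectic representation of $G_v$, and cohomology is that of $K_v$.

### 6.1 Reduction formulas

**Proposition 6.1.** *Let $N\subset V$ be a Lagrangian subrepresentation, and let $\mathcal L_N$ be the preimage of $\mathcal L$ in $H^1(N)$. Then*
$$e_v(V,\mathcal L)=(-1)^{\dim\mathcal L_N-h^0(N)}\det N(-1).$$
*In particular, $e_v(V,0)=(-1)^g$ for archimedean $v$.*

*Proof.* We have $\dim(L\cap Z(N))=g-h^0(N)+\dim\mathcal L_N$. Apply Propositions 4.2 and 4.3. For archimedean $v$, take $N$ with trivial action. ∎

**Proposition 6.2.** *Let $M\subset V$ be an isotropic subrepresentation of dimension $l$. Put $V'=M^\perp/M$ and $t_M=h^0(V/M^\perp)$. Let $\mathcal L\subset H^1(V)$ and $\mathcal L'\subset H^1(V')$ be Lagrangians, and assume that:*

- *(a) each class in $\mathcal L$ comes from a class in $H^1(M^\perp)$ that maps into $\mathcal L'$;*
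- *(b) the connecting map $H^0(V/M^\perp)\to H^1(V')$ has image in $\mathcal L'$.*

*Then*
$$e_v(V,\mathcal L)=(-1)^{t_M+ln_v}\det M(-1)\,e_v(V',\mathcal L').$$

*Proof.* By (a), $L=(L\cap\tilde L')+\delta V$. By (b), a coboundary $\delta w$ lies in $\tilde L'$ exactly when the image of $w$ in $V/M^\perp$ is invariant. Hence $L\cap\tilde L'$ has codimension $l-t_M$ in $L$. Propositions 4.2 and 4.3 give
$$\varepsilon(V,L)=(-1)^{l-t_M}\det M(-1)\,\varepsilon(V',L').$$
Passing to $e_v$ contributes the further factor $(-1)^{l(n_v-1)}$. ∎

Now let $A/K_v$ be an abelian variety whose 2-torsion field has degree a power of 2. The Galois action on $V=T_2A\otimes E$ factors through $G_v$, and any polarization of $A$ makes $V$ symplectic.

For finite $v$, the uniformization of $A$ gives a filtration $M\subset M^\perp\subset V$, where $M$ is the potentially toric part [FC, Sa]. The action on $V/M^\perp$ has finite image. The quotient $V'=M^\perp/M$ is the Tate module of an abelian variety $A'$ with potentially good reduction. The Weil–Deligne representation of $A$ is the sum of that of $A'$ and a twist of the special representation [Sa]. The formula for the root number of such a twist [Ro] gives
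$$W(A/K_v)=(-1)^{t_M}\det(V/M^\perp)(-1)\,W(A'/K_v).\tag{6.1}$$
If $A$ is semistable, then $V/M^\perp$ is unramified, $A'$ has good reduction, and $W(A/K_v)=(-1)^{t_M}$.

### 6.2 Odd places

For odd $v$, the Tate module of an abelian variety has $H^1(V)=0$.

**Proposition 6.3.** *For odd $v$ and $V=T_2A\otimes E$, we have $e_v(V,0)=W(A/K_v)$.*

*Proof.* Here $n_v=2$ and $\chi(-1)=1$. Proposition 6.2 and (6.1) reduce us to potentially good reduction.

Then $V$ is pure of weight $-1$, so all its subquotients have zero cohomology. For any isotropic subrepresentation $M$, passing to $M^\perp/M$ multiplies $e_v$ by $\det M(-1)$, by Proposition 6.2. It has the same effect on the root number, by additivity and duality of local constants [Ta]. We may thus assume that $V$ is an orthogonal sum of absolutely irreducible symplectic representations $U$.

On such a $U$, the eigenvalues of $x$ are simple and form one orbit $\zeta,\zeta^q,\dots$ of 2-power roots of unity. The orbit contains $\zeta^{-1}$, and $\zeta\ne\pm1$ since $\dim U>1$. So $q^i\equiv-1$ modulo the order of $\zeta$, for some $i$. Reduction modulo 4 shows that $i$ is odd. Since $q$ has 2-power order modulo the order of $\zeta$, it follows that $\zeta^q=\zeta^{-1}$. Hence $U$ is induced from a character of the unramified quadratic extension $K'$ of $K_v$.

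We first compute the sign. For any symplectic $V$ on which $x-1$ is invertible, we have $L=\delta V$. The cocycles with $b(x)=0$ form a complement, and they satisfy $b(r_v)=(1-yxy^{-1})b(y)$. By (3.3),
$$s(L)=\frac{\det_V(yxy^{-1}-1)}{\det_V(x-1)}=1.$$
Thus $e_v(V,0)=\pm\sigma(V)$, with a sign depending only on $g$.

To find this sign, take $V=\eta^{\oplus g}\oplus(\eta\chi)^{\oplus g}$ with $\eta$ a ramified quadratic character. Proposition 6.1 gives $e_v=\eta(-1)^g$. The element $\nu_b$ acts by $(-1)^{(q-1)/2}=\eta(-1)$, so $\sigma(V)=\eta(-1)^g$ as well. Hence $e_v(V,0)=\sigma(V)$. Each summand $U$ contributes
$$\sigma(U)=\zeta^{(1-q)/2}\,\frac{\zeta^{-1}-1}{\zeta-1}=-\zeta^{(q+1)/2}.\tag{6.2}$$

We now compute the root number of $U$, using an additive character of level zero. Twist $U$ by a square root of the norm character so that its determinant is trivial. The inducing character is then $\psi\eta'$, where $\eta'$ is the unramified quadratic character of $K'^\times$, and $\psi$ has conductor one and is trivial on $K_v^\times$.

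Induction from $K'$ preserves the root number, and twisting by $\eta'$ changes its sign [Ta]. The theorem of Fröhlich and Queyrut [FQ] states that the root number of $\psi$ is $\psi(\xi)$, for any nonzero $\xi\in K'$ of trace zero. Take $\xi=\beta^{(q+1)/2}$, where $\beta$ is a root of unity of order $q^2-1$. Since $\psi(\beta)$ is an odd power of $\zeta$, we obtain $W(U)=-\zeta^{(q+1)/2}$. This agrees with (6.2). ∎

### 6.3 Places above 2

We give $\chi$ Hodge–Tate weight 1, and we use the following results of Bloch and Kato [BK, §3].

- If $V$ is symplectic and de Rham, then $H^1_f(V)$ is Lagrangian.
- If $N$ is de Rham, then $\dim H^1_f(N)-h^0(N)=\dim_E D_{\rm dR}(N)/\mathrm{Fil}^0$.
- For the Tate module of an abelian variety, $H^1_e=H^1_f=H^1_g$ is the Kummer image. It is also the image of the exponential map from $D_{\rm dR}/\mathrm{Fil}^0$.

**Proposition 6.4.** *If $v\mid2$ and $V$ is crystalline with weights in $\{0,1\}$, then $e_v(V,H^1_f)=1$.*

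*Proof.* By Proposition B.1, we may assume that $V$ has a Lagrangian subrepresentation $N$. The Galois module $B_{\rm cris}\otimes N$ is a direct summand of $B_{\rm cris}\otimes V$, so $\mathcal L_N=H^1_f(N)$.

For an embedding $\tau:K_v\to E$, let $k_\tau$ be the corresponding weight of $\det N$. Since the weights of $N$ are 0 and 1, we have $\dim\mathcal L_N-h^0(N)=\sum k_\tau$.

The crystalline character $\det N$ restricts to $\prod\tau^{\pm k_\tau}$ on the units of $K_v$, the sign depending on the normalization of reciprocity. So $\det N(-1)=(-1)^{\sum k_\tau}$. Apply Proposition 6.1. ∎

**Proposition 6.5.** *If $v\m2$ and $A$ is semistable, then $e_v(T_2A\otimes E,H^1_f)=W(A/K_v)$.*

*Proof.* We apply Proposition 6.2 to the toric part $M$, with $\mathcal L'=H^1_f(V')$.

The quotient $V/M^\perp$ is unramified, so $M^\perp$ and $V$ have the same $D_{\rm dR}/\mathrm{Fil}^0$. Naturality of the exponential map gives (a). A class in the image of the connecting map is represented by a subquotient of the de Rham representation $V$. It therefore lies in $H^1_g(V')=H^1_f(V')$, which is (b).

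Since $M$ is the twist by $\chi$ of an unramified representation,
$$\det M(-1)=(-1)^{l[K_v:\mathbb Q_2]}=(-1)^{ln_v}.$$
By Proposition 6.4, $e_v(V',H^1_f)=1$. So the local sign of $V$ is $(-1)^{t_M}$, which is the root number. ∎

### 6.4 Main theorems

**Theorem 6.6.** *Let $A$ be an abelian variety over a number field $K$, semistable at the places above 2. If $\mathrm{Gal}(K(A[2])/K)$ is a 2-group, then*
$$(-1)^{\operatorname{rk}_2(A/K)}=W(A/K).$$

*Proof.* Choose $S$ as in Section 5.2, containing the places of bad reduction. The Galois image on $V=T_2A\otimes E$ is pro-2, so $V$ is a symplectic representation of $G$. It has no invariants. Every cocycle with values in $V$ that is unramified outside $S$ factors through $G$.

Take $\mathcal L_v=H^1_f$ above 2 and $\mathcal L_v=0$ elsewhere. These are the Kummer images, so $\dim\operatorname{Sel}=\operatorname{rk}_2(A/K)$.

The local root number is $(-1)^g$ at archimedean places and 1 outside $S$. By Propositions 6.1, 6.3 and 6.5, the product in Theorem 5.3 is $W(A/K)$. ∎

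To pass to general Galois images, we use the following theorem of T. and V. Dokchitser [DM, Theorem B.1], which rests on [DD1].

> Let $K'/K$ be a finite Galois extension with group $\Gamma$, and let $A/K$ be principally polarized. Suppose that $\mathrm{Sha}(A/K')$ has finite $p$-primary part for each odd prime $p$ dividing $|\Gamma|$, and that the places of non-semistable reduction have cyclic decomposition groups in $\Gamma$. If (1.1) holds over $K'^H$ for every 2-subgroup $H\subset\Gamma$, then it holds over $K$.

**Theorem 6.7.** *Let $A$ be a principally polarized abelian variety over a number field $K$, and put $K'=K(A[2])$. Assume that $\mathrm{Sha}(A/K')$ has finite $p$-primary part for every prime $p$ dividing $2[K':K]$. If $A$ is semistable, then*
$$(-1)^{\operatorname{rk}A(K)}=W(A/K).$$
*More generally, this holds if every place of non-semistable reduction is odd and has cyclic decomposition group in $K'/K$.*

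*Proof.* Let $H\subset\mathrm{Gal}(K'/K)$ be a 2-subgroup. Theorem 6.6 applies to $A$ over $K'^H$. The restriction map $\mathrm{Sha}(A/K'^H)\to\mathrm{Sha}(A/K')$ has finite kernel, so $\operatorname{rk}_2(A/K'^H)=\operatorname{rk}A(K'^H)$. Thus (1.1) holds over $K'^H$, and the quoted theorem applies. ∎

## 7 Examples

### 7.1 Elliptic curves

Suppose $g=1$, $v$ is odd, $q\equiv3\pmod4$, and inertia acts through a group of order 4. Formula (6.2) gives $e_v=-i^{(q+1)/2}$. This is $1$ for $q\equiv3\pmod8$ and $-1$ for $q\equiv7\pmod8$, in agreement with Rohrlich's value $\left(\frac{-2}{q}\right)$ [Ro].

### 7.2 Jacobians

Let $X/K$ be a curve of genus $g\ge2$ with semistable reduction everywhere. Let $t_v$ be the rank of the Frobenius invariants in the first homology of the geometric dual graph at $v$. Under the finiteness assumption of Theorem 6.7,
$$\operatorname{rk}\operatorname{Jac}(X)(K)\equiv g\cdot\#\{v\mid\infty\}+\sum_vt_v\pmod2.$$
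If $X$ is a hyperelliptic curve $y^2=f(x)$ and the Galois group of $f$ is a 2-group, this congruence holds unconditionally for $\operatorname{rk}_2$.

## A Lattices

**Lemma A.1.** *Let $V$ be a symplectic representation of a pro-2 group. After a finite extension of $E$, it has a symplectic basis in which the group acts by integral matrices congruent to 1 modulo $\varpi$.*

*Proof.* Let $T$ be maximal among the stable lattices on which $B$ is integral, and let $T^\#$ be its dual. If $\varpi^jT^\#\subset T$ with $j\ge2$, then $B$ is integral on $T+\varpi^{j-1}T^\#$. Maximality therefore gives $\varpi T^\#\subset T$. After adjoining $\sqrt\varpi$, the stable lattice $T+\sqrt\varpi\,T^\#$ is self-dual.

A 2-group acting on the reduction of this lattice preserves a complete isotropic flag. So it is upper unitriangular modulo a uniformizer, in a suitable symplectic basis $e_1,\dots,e_g,e_{-g},\dots,e_{-1}$.

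Adjoin a $(2g+1)$-th root $\rho$ of that uniformizer, and conjugate by
$$\operatorname{diag}(\rho^g,\dots,\rho,\rho^{-1},\dots,\rho^{-g}).$$
All off-diagonal entries now have positive valuation. ∎

## B Deformations of crystalline representations

We combine Kisin's modules with coefficients [Ki2] with a factorization modelled on the splitting construction of Pappas and Rapoport [PaR].

**Breuil–Kisin modules.** Let $v\mid2$, and let $\kappa$ be the residue field of $K_v$. Put $\mathfrak S=W(\kappa)[[u]]$, with Frobenius $\varphi(u)=u^2$. Let $\mathsf E(u)$ be the Eisenstein polynomial of a uniformizer. Let $G_\infty$ be the absolute Galois group of the extension generated by compatible $2^j$-th roots of that uniformizer.

A *Breuil–Kisin module* is here a finite free $\mathfrak S$-module with a $\varphi$-semilinear endomorphism whose linearization has cokernel killed by $\mathsf E$. Let $T(\cdot)$ be Fontaine's covariant functor to representations of $G_\infty$, twisted by $\chi$. It is exact. We use two results.

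- Restriction from crystalline representations to representations of $G_\infty$ is fully faithful [Ki1, Corollary 2.1.14].
- $T(\cdot)$ induces an equivalence between Breuil–Kisin modules and Galois stable lattices in crystalline representations with weights in $\{0,1\}$. For the prime 2, this is [Ki1] together with [KimW, Lau, Liu].

The lattice $\mathbb Z_2(\chi)$ corresponds to $\mathfrak S$. The lattice $\mathbb Z_2$ corresponds to a module of rank one with Frobenius $c\mathsf E$, where $c$ is a unit.

We take $E$ to contain all conjugates of $K_v$. Then $\mathfrak S\otimes\mathcal O=\prod_\alpha\mathcal O[[u]]$, and $\varphi$ permutes the factors cyclically. In each factor, $\mathsf E=\prod_{j=1}^e(u-\pi_j)$. A Breuil–Kisin module with an $\mathcal O$-action is free over $\mathfrak S\otimes\mathcal O$, by the Auslander–Buchsbaum formula. It is thus given by one Frobenius matrix for each $\alpha$.

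**Proposition B.1.** *Let $V$ be a symplectic representation of $G_v$, crystalline with weights in $\{0,1\}$. After enlarging $E$, there is another such representation $V_0$ that has a Lagrangian subrepresentation and satisfies*
$$e_v(V_0,H^1_f)=e_v(V,H^1_f).$$

*Proof.* **Step 1: factorization.** Take a self-dual lattice $T\subset V$ as in Lemma A.1, with Breuil–Kisin module $\mathfrak M$. By the two results above, $\mathfrak M$ has a perfect alternating form for which the Frobenius matrices are similitudes with multiplier $c\mathsf E$.

A stable Lagrangian in $T/\varpi$ corresponds to a $\varphi$-stable Lagrangian in $(\mathfrak M/\varpi)[1/u]$. Its intersection with $\mathfrak M/\varpi$ is a Lagrangian direct summand. Choose symplectic bases adapted to this summand modulo $\varpi$. Each Frobenius matrix $X$ is then triangular modulo $\varpi$. Here and below, *triangular* means block upper triangular with blocks of size $g$.

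The image of $X(\pi_1)$ is isotropic, so it lies in a Lagrangian summand of $\mathcal O^{2g}$. By the Bruhat decomposition over $k$ and smoothness, this summand is the image of a coordinate Lagrangian under some $a_1\in\mathrm{Sp}_{2g}(\mathcal O)$ with triangular reduction.

Consequently $X=a_1D_1X'$ with $X'$ integral. Here $D_1$ is diagonal, with entries 1 on the coordinate Lagrangian and $u-\pi_1$ on the other coordinates. The multiplier of $X'$ is $c\mathsf E/(u-\pi_1)$. Iterating gives
$$X=a_1D_1a_2D_2\cdots a_eD_ea_{e+1},$$
where $a_{e+1}\in\mathrm{GSp}_{2g}(\mathcal O[[u]])$ has multiplier $c$. The reduction of $a_{e+1}$ is triangular, because those of $X$ and of all the other factors are triangular and invertible over $k((u))$.

**Step 2: the family.** Put $\mathcal R=\mathcal O[[t]]$. Choose a triangular matrix $a_j^\circ$ with the same reduction and multiplier as $a_j$. We have $\mathcal R/t(t-\varpi)=\mathcal O\times_k\mathcal O$. Since $\mathrm{Sp}_{2g}$ is smooth, there is $a_j(t)\in\mathrm{GSp}_{2g}(\mathcal R[[u]])$ with that multiplier, such that
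$$a_j(0)=a_j^\circ,\qquad a_j(\varpi)=a_j.$$

Substituting these matrices in the factorization gives matrices $X(t)$ with multiplier $c\mathsf E$. Modulo any distinguished polynomial $p(t)$, they define a Breuil–Kisin module with an action of $\mathcal R/p(t)$. Its lattice is free over $\mathcal R/p(t)$ and compatible with further quotients, by the exactness of Fontaine's functor.

The inverse limit over $p(t)$ is a Galois representation on a free $\mathcal R$-module $T_{\mathcal R}$. Its perfect alternating form has multiplier $\chi$, by full faithfulness of restriction to $G_\infty$. Its residual representation is $T/\varpi$, so it factors through $G_v$.

Each $\tau\in\varpi\mathcal O$ gives a specialization $T_\tau\subset V_\tau$, crystalline with weights in $\{0,1\}$. We have $V_\varpi=V$. The matrices $X(0)$ and $c\mathsf E X(0)^{-1}$ are integral and triangular. So the first $g$ basis vectors span a Breuil–Kisin submodule, which gives a Lagrangian subrepresentation of $V_0$.

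**Step 3: lifting cocycles.** Let $L_\tau\subset Z(V_\tau)$ be the preimage of $H^1_f(V_\tau)$. Fix $\tau_0\in\varpi\mathcal O$ and a cocycle $a\in L_{\tau_0}$ with values in $T_{\tau_0}$. We claim that $a$ lifts to a $T_{\mathcal R}$-valued cocycle whose specializations lie in $L_\tau$ for all $\tau$.

By self-duality, $a$ defines a crystalline extension
$$0\to\mathcal O(\chi)\to T'\to T_{\tau_0}\to0.$$
The first map corresponds to a $\varphi$-fixed element $\mathfrak m$ of the Breuil–Kisin module of $T'$, nonzero modulo $\varpi$. If one component of its reduction were divisible by $u$, iterating $\varphi$ would make all its components zero. So $\mathfrak m$ is part of a basis.

The quotient by $\mathfrak m$ is a Breuil–Kisin module with lattice $T_{\tau_0}$. By the equivalence above, the Frobenius matrices of $T'$ can therefore be written
$$\begin{pmatrix}1&Y\\0&X(\tau_0)\end{pmatrix}.$$
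Replace $X(\tau_0)$ by $X(t)$, keeping $Y$ fixed. The cokernel of the resulting matrix is that of $X(t)$, so it is killed by $\mathsf E$. As in Step 2, we obtain an extension of $T_{\mathcal R}$ by $\mathcal R(\chi)$ whose specializations are all crystalline. Lifting the linear splitting that defines $a$ proves the claim.

**Step 4: constancy of the sign.** Lift a basis of $L_{\tau_0}$ in this way, to cocycles $e_i(t)$. Complete $e(\tau_0)$ to a basis of $Z(V_{\tau_0})$ by constant integral vectors $f_j$.

The series $\operatorname{vol}(e(t),f)\in\mathcal R$ is nonzero at $\tau_0$, so it has finitely many zeros. Away from them, $e(\tau)$ is a basis of $L_\tau$, and
$$\varepsilon(V_\tau,L_\tau)=\frac{c_g\,\sigma(V_\tau)\operatorname{vol}(e(\tau),f)}{\det\langle e_i(\tau),f_j\rangle}.$$
The numerator and the denominator are specializations of elements of $\mathcal R$. Their squares agree at infinitely many points, so these two elements agree up to sign.

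Thus $\varepsilon(V_\tau,L_\tau)$ is constant on a cofinite subset of $\varpi\mathcal O$ containing $\tau_0$. The subsets obtained for $\tau_0=0$ and $\tau_0=\varpi$ meet, which proves the proposition. ∎
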